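\documentclass{gtart}
\usepackage{amsmath,amsfonts,amsthm,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{conj}[thm]{Conjecture}
\newtheorem*{theorem}{Theorem}

\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{notation}[thm]{Notation}

\DeclareMathOperator{\lc}{lc}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\adj}{adj}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Hom}{Hom}

\begin{document}

\title{Random 3-manifolds are rarely fibred}
\author{Claude}
\date{Autonomous unpublished manuscript}
\authors{}

\begin{abstract}
Dunfield and D.~Thurston conjectured that a tunnel number one manifold with torus boundary, produced by a long random walk in the mapping class group, almost never fibres over the circle. We prove this, in every Heegaard genus and with an exponential rate. The same method shows that the closure of a random $n$-braid is almost never fibred when $n\ge4$, although it almost always is when $n=3$. The proof factors the topmost term of the Alexander polynomial along subwords.
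\end{abstract}

\maketitle

\section{Introduction}

Dunfield and W.~Thurston \cite{DW} defined a random 3-manifold by choosing the gluing map of a Heegaard splitting through a random walk. A closed manifold of this kind is almost always a rational homology sphere, so it cannot fibre over the circle. For manifolds with torus boundary the first Betti number is positive, and this obstruction disappears.

Let $U$ be a handlebody of genus $g\ge2$, with boundary $\Sigma$. Fix disjoint simple closed curves $\beta_1,\dots,\beta_{g-1}\subset\Sigma$ with connected complement. For $w$ in the mapping class group $\Mod(\Sigma)$, let $M(w)$ be the result of attaching 2-handles to $U$ along the curves $w(\beta_j)$. Its boundary is a torus, and every compact connected orientable 3-manifold bounded by a torus arises in this way for some $g$. When $g=2$, one says that $M(w)$ has {\it tunnel number one}.

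Call a probability measure $\mu$ on a countable group $G$ {\it admissible} if its support generates $G$ as a semigroup. The {\it random walk} is the product $w_N=s_1\cdots s_N$ of independent elements with law $\mu$. Dunfield and D.~Thurston \cite{DT} asked how common fibring is, and proposed the following answer.

\begin{conj}\label{conj}
Let $g=2$, and let $\mu$ be uniform on a finite symmetric generating set of $\Mod(\Sigma)$. Then the probability that $M(w_N)$ fibres over the circle tends to $0$ as $N\to\infty$.
\end{conj}

They supported the conjecture by experiments, and proved its analogue for a different model, in which the attaching curve is picked by its Dehn--Thurston coordinates. Their proof rests on Brown's criterion for groups with two generators and one relator, so it is confined to genus two. We know of no earlier result of this kind for the random walk model, or in higher genus.

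Write $\lc\Delta$ for the coefficient of the {\it topmost term} of a Laurent polynomial $\Delta$. For a fibration with connected fibre, the Alexander polynomial is the characteristic polynomial of the monodromy, so $\lc\Delta=\pm1$. Our main result is

\begin{thm}\label{mainthm}
Let $g\ge2$, and let $\mu$ be any admissible measure on $\Mod(\Sigma)$. There are $c,C>0$ such that, with probability at least $1-Ce^{-cN}$,
$$b_1(M(w_N))=1\quad\text{and}\quad|\lc\Delta_{M(w_N)}|\ge e^{cN}.$$
\end{thm}

\begin{cor}
In every genus $g\ge2$, the probability that $M(w_N)$ fibres over the circle decays exponentially. In particular, Conjecture \ref{conj} is true.
\end{cor}

The same question can be asked for oriented links in $S^3$, presented as closed braids. Here the answer depends on the number of strands.

\begin{thm}\label{braidthm}
Let $\mu$ be a finitely supported admissible measure on the braid group $B_n$, for which the exponent sum has mean zero. Let $L_N$ be the closure of $w_N$. There are $c,C>0$ with the following properties.
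\newline i) If $n=3$, then $L_N$ is fibred with probability at least $1-Ce^{-cN}$.
\newline ii) If $n\ge4$, then with probability at least $1-CN^{-1/2}$ we have $|\lc\Delta_{L_N}|\ge e^{cN}$, and hence $L_N$ is not fibred.
\end{thm}

Theorem \ref{braidthm} i) relies on Ni's study of closed 3-braids \cite{Ni}. (The fibred ones were also classified by Stoimenow \cite{Sto}.) Ni computes the topmost term of knot Floer homology by replacing short subwords. In each of his skein triangles, one of the three terms sits in too low a degree to matter, so the topmost term passes to a simpler word. Something similar happens for the Alexander polynomial of a long word. Certain subwords act as an operator of rank one, plus a term whose degree is too low to matter. The topmost coefficient then splits as a product, with one factor for each such subword. Ni's replacements leave the topmost term unchanged. With four strands, or on a closed surface, there are subwords whose factor is larger than $1$.

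\begin{rem}
Neighbouring parts of a random word may cancel a subword, and we must show that this is rare. Our argument for it is a variant of Gou\"ezel's pivoting method \cite{Go}, which P\'eneau \cite{Pe} has adapted to matrix products. Finite families of proximal elements in general position go back to Abels, Margulis and Soifer \cite{AMS}. The idea that one special subword should obstruct fibring appears in \cite{DT}, as the ``magic splitting sequence''. An extra difficulty in Theorem \ref{mainthm} is that the cohomology class defining $\Delta$ depends on the whole word. Thus $\Delta$ is not a matrix coefficient of any one representation of $\Mod(\Sigma)$.
\end{rem}

\begin{rem}
Some hypothesis on the exponent sum is needed in Theorem \ref{braidthm}. If $\mu$ is supported on the standard generators, their inverses and the full twist, with nearly all its mass on the full twist, then $w_N$ is almost always a positive braid involving every generator. Its closure is then fibred \cite{St}.
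\end{rem}

Section 2 treats topmost terms of random matrix products. Section 3 proves Theorem \ref{braidthm}, where the cohomology class is fixed. Section 4 deals with a varying class and proves Theorem \ref{mainthm}.

\section{Topmost terms of random products}

We first describe the subwords along which a topmost term factors. We then explain how to find them in a group, and in a random walk.

\begin{notation}
Let $\mathcal R=\mathbb Z((t^{-1}))\subset\mathbb Q((t^{-1}))$. For a nonzero series $a$, let $\deg a$ be the highest exponent in $a$, and $\lc a$ its coefficient. Put $\deg0=-\infty$ and $\lc0=0$. The function $\lc$ is multiplicative, and the units of $\mathcal R$ are its elements with $\lc a=\pm1$. The degree of a matrix is the largest degree of an entry, so $\deg XY\le\deg X+\deg Y$.

An event depending on $N$ is {\it overwhelmingly likely} if it fails with probability at most $Ce^{-cN}$, for some $c,C>0$.
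\end{notation}

\begin{defn}\label{block}
Let $D\ge2$ and $s=3\cdot6^4D$. A {\it block} of size $D$ is a list of matrices
$$P(1),\dots,P(s),\quad Z,\quad Q(1),\dots,Q(s)$$
in $GL_D(\mathcal R)$, together with a column $v$ and a row $f$ over $\mathcal R$, a nonzero $\zeta\in\mathbb Q((t^{-1}))$ and a number $\kappa>0$, such that:
\newline i) $v$, $f$ and all $P(a)$, $Q(b)$ have degree less than $\kappa$;
\newline ii) any $D$ of the $s$ columns $P(a)v$ have determinant of degree greater than $-\kappa$, and so do any $D$ of the $s$ rows $fQ(b)$;
\newline iii) the matrix $E=Z-\zeta vf$ satisfies $\deg E<\deg\zeta-(8D+8)\kappa$.

The block is {\it heavy} if $|\lc\zeta|\ge2$. A {\it random element} of the block is $P(a)ZQ(b)$, where $a$ and $b$ are independent and uniform.
\end{defn}

\begin{thm}\label{product}
Let $m\ge8$, and let $G_1,\dots,G_m$ be independent random elements of blocks of size $D$, with constants $\kappa_1,\dots,\kappa_m$. The blocks may all be different. Fix $A_1,\dots,A_{m-1}\in GL_D(\mathcal R)$ and a nonzero $D\times D$ matrix $A_m$ over $\mathcal R$. Put $X=G_1A_1\cdots G_mA_m$. With probability at least $1-2^{-m}$, both of the following hold.
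\newline i) If all the blocks are heavy, then $|\lc\tr X|\ge2^{m/2}$.
\newline ii) If $A_m$ is invertible, then $\deg\tr X\ge\frac1D\deg\det X+\frac m2\min_i\kappa_i$.
\end{thm}

Nothing is assumed about the sizes of the $A_i$ or the ratios of the $\kappa_i$. The proof needs two lemmas.

\begin{lem}\label{transverse}
Fix a block and a matrix $Y$ with $D$ columns. For all but at most $D-1$ values of $a$,
$$\deg(YP(a)v)\ge\deg Y-2D\kappa.$$
The same is true of $fQ(b)Y$, if $Y$ has $D$ rows.
\end{lem}
\begin{proof}
We may assume $Y\ne0$. Suppose $D$ values of $a$ fail, and let $B$ be the matrix formed by the corresponding columns $P(a)v$. Since $Y=(YB)\adj(B)/\det B$,
$$\deg Y\le\deg(YB)+2(D-1)\kappa+\kappa<\deg Y,$$
which is absurd. The second statement follows by transposing.
\end{proof}

Write $G_i=P_iZ_iQ_i$, and let $v_i,f_i,\zeta_i,E_i$ be the data of the $i$th block. Indices are read cyclically modulo $m$. For $i\ne j$, put
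$$W_{ij}=A_iG_{i+1}A_{i+1}\cdots G_{j-1}A_{j-1},\qquad c_{ij}=f_iQ_iW_{ij}P_jv_j\in\mathcal R.$$
All factors of $W_{ij}$ are invertible, except possibly one copy of $A_m$. Hence $W_{ij}\ne0$. Call the ordered pair $(i,j)$ {\it good} if
\begin{align}
\deg(W_{ij}P_jv_j)&\ge\deg W_{ij}-2D\kappa_j,\label{g1}\\
\deg c_{ij}&\ge\deg(W_{ij}P_jv_j)-2D\kappa_i,\label{g2}\\
\deg c_{ij}&\ge\deg(f_iQ_iW_{ij})-2D\kappa_j,\label{g3}
\end{align}
and {\it bad} otherwise. A good pair has $c_{ij}\ne0$. Condition on all the random choices except $Q_i$ and $P_j$. This fixes $W_{ij}$, and by Lemma \ref{transverse} each inequality fails with probability at most $D/s$. So the conditional probability that $(i,j)$ is bad is at most $6^{-4}$.

\begin{lem}\label{survive}
With probability at least $1-2^{-m}$, there is a set $S$ of more than $m/2$ indices in which every cyclically consecutive pair is good.
\end{lem}
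\begin{proof}
Start with all $m$ indices. If a cyclically consecutive pair of remaining indices is bad, delete both members of the first such pair. Stop when no such pair is left, or when $q=\lceil m/4\rceil$ pairs have been deleted. If fewer than $q$ pairs are deleted, the remaining indices form the set $S$.

Suppose $q$ pairs are deleted. When $(i,j)$ is deleted, all indices strictly inside the cyclic interval from $i$ to $j$ have already gone. The interval of an earlier pair contains neither $i$ nor $j$, so it lies inside this interval or is disjoint from it. Thus the deleted pairs are matched like brackets. They can be recovered by recording whether each index is a first member, a second member, or undeleted. So at most $3^m$ sets of $q$ pairs can occur.

Fix one such set, and an order of deletion with the nesting property above. Whether a pair is bad depends only on the choices made in its interval. So the events for the pairs preceding $(i,j)$ involve neither $Q_i$ nor $P_j$. It follows that all $q$ pairs are bad with probability at most $6^{-4q}\le6^{-m}$. Summing over the sets gives $2^{-m}$.
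\end{proof}

\begin{proof}[Proof of Theorem \ref{product}]
Let $S$ be as in Lemma \ref{survive}, and let $i'$ denote the successor of $i$ in $S$. Then
$$\tr X=\tr\prod_{i\in S}Z_i\,(Q_iW_{ii'}P_{i'}).$$
Substitute $Z_i=\zeta_iv_if_i+E_i$ for $i\in S$, and expand. The term with no $E_i$ is
$$T=\prod_{i\in S}\zeta_ic_{ii'}\ne0.$$

We claim that every other term has lower degree. In such a term, attach each $f_i$ to the bracket after it and each $v_i$ to the bracket before it. Write $j=i'$ and $W=W_{ij}$. The bracket between $i$ and $j$ becomes either $c_{ij}$ or one of three matrices, according to which ends carry an $E$. By (\ref{g1})--(\ref{g3}), these satisfy
\begin{align*}
\deg(Q_iWP_jv_j)&\le\deg c_{ij}+(2D+1)\kappa_i,\\
\deg(f_iQ_iWP_j)&\le\deg c_{ij}+(2D+1)\kappa_j,\\
\deg(Q_iWP_j)&\le\deg c_{ij}+(2D+1)(\kappa_i+\kappa_j).
\end{align*}
Each $E_i$ is adjacent to two brackets. So the term using $E_i$ exactly for $i\in I$, where $I\ne\emptyset$, has degree at most
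$$\deg T+\sum_{i\in I}\big(\deg E_i-\deg\zeta_i+(4D+2)\kappa_i\big)<\deg T.$$
Hence $\tr X$ and $T$ have the same topmost term. The numbers $\lc c_{ii'}$ are nonzero integers, and i) follows.

For ii), use $\det Z=\det E+\zeta f\adj(E)v$. In any block this gives
$$\tfrac1D\deg\det Z<\deg\zeta-\tfrac{8D^2-10}D\kappa\le\deg\zeta-(4D+3)\kappa.$$
Therefore $\frac1D\deg\det G_i<\deg\zeta_i-(4D+1)\kappa_i$. Also $\deg W\ge\frac1D\deg\det W$ for every $W$. By (\ref{g1}) and (\ref{g2}),
$$\deg T\ge\sum_{i\in S}(\deg\zeta_i-4D\kappa_i+\deg W_{ii'})\ge\tfrac1D\deg\det X+\sum_{i\in S}\kappa_i,$$
as required.
\end{proof}

We now construct blocks. In Section 4 one list of matrices must serve for an open set of cohomology classes, so we work with several variables.

\begin{notation}\label{several}
Let $H$ be a free abelian group of finite rank, written multiplicatively, and let $1\ne z\in H$. Put $\mathcal L=\mathbb Z[H][(z-1)^{-1}]$. A homomorphism $\phi\colon H\to\mathbb Z$ with $\phi(z)\ne0$ gives a ring map $\mathcal L\to\mathcal R$, $h\mapsto t^{\phi(h)}$, called {\it specialization at $\phi$}.

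Fix a norm on $\Hom(H,\mathbb R)$, and an injective $\phi_0\colon H\to\mathbb R$ of norm one. Let $\mathcal K$ be the field of series $\sum a_hh$, $a_h\in\mathbb Q$, having only finitely many terms with $\phi_0(h)$ above any given bound. Using $\phi_0(h)$ as the degree of $h$, we define $\deg$ and $\lc$ on $\mathcal K$ as before. This is a complete valued field. It contains $\mathcal L$, and $\mathbb Q[H]$ is dense in it.

We will use one consequence of Hensel's lemma. If a $2\times2$ matrix has trace $a$ and determinant $b\ne0$, with $2\deg a>\deg b$, then it has two distinct eigenvalues in $\mathcal K$. The one of higher degree has the same topmost term as $a$.
\end{notation}

\begin{prop}\label{exist}
Let $\Gamma\subset GL_d(\mathcal L)$ be a Zariski dense subgroup, and let $1\le k<d$. Suppose some $Z_0\in\Gamma$ is diagonalizable over $\mathcal K$, with eigenvalues satisfying
$$\deg\lambda_1\ge\dots\ge\deg\lambda_k>\deg\lambda_{k+1}\ge\dots\ge\deg\lambda_d.$$
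Then there are matrices $P(a),Z,Q(b)\in\wedge^k\Gamma$ and an open cone $\mathcal C\subset\Hom(H,\mathbb R)$ containing $\phi_0$, such that these matrices specialize to a block at every integral $\phi\in\mathcal C$. If $|\lc(\lambda_1\cdots\lambda_k)|>1$, all these blocks can be taken heavy.
\end{prop}
\begin{proof}
Put $D=\binom dk$, $Y=\wedge^kZ_0$ and $\lambda=\lambda_1\cdots\lambda_k$. Then $\lambda$ is a simple eigenvalue of $Y$, of higher degree than all the others. So $Y^\ell/\tr Y^\ell$ converges to a rank one matrix $v_\infty f_\infty$ over $\mathcal K$.

The group $GL_d$ is connected and acts irreducibly on $\wedge^k\mathcal K^d$. Hence a finite product of functions $\gamma\mapsto y(\wedge^k\gamma)v_\infty$, with $y$ a nonzero row, does not vanish identically on $\Gamma$. In other words, the orbit of $v_\infty$ lies in no finite union of proper subspaces. We can therefore choose $P(1),\dots,P(s)$ one at a time, so that any $D$ of the columns $P(a)v_\infty$ are independent. Choose the $Q(b)$ likewise for $f_\infty$. Take $\kappa$ so large that conditions i) and ii) of Definition \ref{block} hold over $\mathcal K$ for $v_\infty$ and $f_\infty$.

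Approximate $v_\infty,f_\infty$ by $v',f'$ with entries in $\mathbb Q[H]$, so closely that i) and ii) persist and
$$\deg(v_\infty f_\infty-v'f')<-(8D+8)\kappa.$$
Let $q$ be a common denominator for the coefficients of $v'$ and $f'$. Set
$$v=qv',\quad f=qf',\quad Z=Y^\ell,\quad\zeta=q^{-2}\tr Y^\ell.$$
For large $\ell$, condition iii) holds over $\mathcal K$. Moreover $\lc\zeta=q^{-2}(\lc\lambda)^\ell$, so we can arrange $|\lc\zeta|\ge2$ if $|\lc\lambda|>1$.

The three conditions are finitely many strict inequalities. They are homogeneous and linear in $\kappa$ and in the degrees of finitely many elements of $\mathcal L\otimes\mathbb Q$. Let $\phi$ be integral, with $\phi/|\phi|$ close to $\phi_0$. Then $\phi(z)\ne0$, and $\phi$ orders the monomials in the numerators and denominators of these elements just as $\phi_0$ does. So an element with topmost term $a_hh$ specializes to one with topmost term $a_ht^{\phi(h)}$. Since $\phi(h)/|\phi|$ is close to $\phi_0(h)$, the inequalities hold after specialization, with $|\phi|\kappa$ in place of $\kappa$. The value of $\lc\zeta$ is unchanged.
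\end{proof}

\begin{rem}\label{powers}
Let $\tau\ge1$. The hypotheses of Proposition \ref{exist}, including the last one, pass to any subgroup of $\Gamma$ containing all $\tau$th powers. Indeed, the $\tau$th power map of $GL_d$ is dominant, and $Z_0$ can be replaced by $Z_0^\tau$.
\end{rem}

The next lemma is a standard way of finding prescribed random factors inside a random walk; compare \cite{Go}.

\begin{lem}\label{couple}
Let $\mu$ be admissible on $G$. There is a normal subgroup $G_0$, with $G/G_0$ cyclic of finite order $\tau$, which has the following property. For every finitely supported probability measure $\nu$ on $G_0$, there is $c>0$ such that $w_N$ can be realized as
$$w_N=u_0g_1u_1\cdots g_mu_m.$$
Here $m$ and the $u_i$ are random, and $m\ge cN$ is overwhelmingly likely. Given $m,u_0,\dots,u_m$, the $g_i$ are independent with law $\nu$.
\end{lem}
\begin{proof}
Consider words in the support of $\mu$. The lengths of those representing $1$ form an additive semigroup. Let $\tau$ be their greatest common divisor; the semigroup contains all large multiples of $\tau$. Length modulo $\tau$ defines a homomorphism on $G$, and we let $G_0$ be its kernel. Each element of $G_0$ is represented by words of every large length divisible by $\tau$. So for some $\ell$ and some $0<\epsilon<1$, we can write $\mu^{*\ell}=\epsilon\nu+(1-\epsilon)\nu'$ with $\nu'$ a probability measure.

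Divide the walk into $\lfloor N/\ell\rfloor$ segments of length $\ell$ and a remainder. Mark each segment independently with probability $\epsilon$. Draw the marked segments $g_i$ from $\nu$ and the others from $\nu'$. The bound on $m$ is Hoeffding's inequality.
\end{proof}

\section{Random closed braids}

Let $\psi\colon B_n\to GL_{n-1}(\mathbb Z[t^{\pm1}])$ be the reduced Burau representation. The matrix $\psi(\sigma_i)$ changes only the $i$th coordinate, by
$$x_i\mapsto tx_{i-1}-tx_i+x_{i+1},\qquad x_0=x_n=0.$$
The full twist acts as $t^n$, and $\det\psi(w)=(-t)^{e(w)}$, where $e$ is the exponent sum. Put $\chi_k(w)=\tr\wedge^k\psi(w)$. If $L$ is the closure of $w$, Burau's formula \cite{Bi} says that, up to a factor $\pm t^a$,
\begin{equation}\label{burau}
(1+t+\dots+t^{n-1})\Delta_L=\det(I-\psi(w))=\sum_{k=0}^{n-1}(-1)^k\chi_k(w).
\end{equation}
In this section we use Notation \ref{several} with $H=\langle t\rangle$, $z=t$ and $\phi_0(t)=1$. The following fact is well known.

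\begin{lem}\label{dense}
The group $\psi(B_n)$ is Zariski dense in $GL_{n-1}$.
\end{lem}
\begin{proof}
Let $\mathfrak g$ be the Lie algebra of the closure. Write $\psi(\sigma_i)=I+e_iy_i$, where $e_i$ is the $i$th basis vector and $y_i=tx_{i-1}-(1+t)x_i+x_{i+1}$. The $y_i$ are independent, as one sees at $t=0$. The matrix $\psi(\sigma_i)$ is diagonalizable, and $-t$ is not a root of unity. So $\mathfrak g$ contains the projection $\pi_i$ proportional to $e_iy_i$.

For $X\in\mathfrak g$, the matrix $\pi_iX(1-\pi_i)$ is an eigencomponent of $X$ under $\operatorname{ad}\pi_i$, so it lies in $\mathfrak g$. Since $\pi_iX\pi_i$ is a multiple of $\pi_i$, we get $\pi_iX\in\mathfrak g$. As $y_i(e_{i\pm1})\ne0$, repeated use of this gives $e_iy_j\in\mathfrak g$ for all $i,j$.
\end{proof}

The next lemma is where the fourth strand is used.

\begin{lem}\label{four}
Let $n\ge4$ and $1\le k\le n-2$. Some matrix in $\psi(B_n)$ has $n-1$ eigenvalues in $\mathcal K$ of distinct degrees, such that the product of the $k$ highest has topmost coefficient $2$.
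\end{lem}
\begin{proof}
First let $n=4$, and put $b=\sigma_1^2\sigma_3^2\sigma_2^2$. Both $\sigma_1\sigma_3$ and $\sigma_2$ preserve the line through $(1,0,-t)$, acting on it by $-t$ and $1$. They also preserve the plane $x_3=tx_1$. In the coordinates $x_1,x_2$ they act on it by
$$\begin{pmatrix}-t&1\\0&1\end{pmatrix}\quad\text{and}\quad\begin{pmatrix}1&0\\2t&-t\end{pmatrix}.$$
On this plane $b$ has trace $2t^3-2t^2+2t$ and determinant $t^4$. So the eigenvalues of $\psi(b)$ have topmost terms $2t^3$, $t^2$ and $t/2$.

For general $n$, let $F_j$ be the span of $e_1,\dots,e_{j-1}$. The full twist $\theta_j$ on the first $j$ strands acts as $t^j$ on $F_j$, and trivially on $F_n/F_j$. Hence $b\,\theta_4^{a_4}\cdots\theta_n^{a_n}$ preserves the flag $F_4\subset\dots\subset F_n$. Put $d_j=\sum_{i\ge j}ia_i$. The eigenvalues of this braid are the three above multiplied by $t^{d_4}$, together with $t^{d_5},\dots,t^{d_n}$. The $d_j$ can be any prescribed multiples of $n!$. Take $d_4=0$, and take the others distinct and nonzero, with exactly $\min(k-1,n-4)$ of them positive.
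\end{proof}

For three strands we use the following result. It combines Xu's normal form \cite{Xu} with Propositions 2.6 and 3.3 of \cite{Ni}.

\begin{theorem}[Ni]
A 3-braid whose closure is not fibred is conjugate to a positive word, or to the inverse of a positive word, in $\sigma_1$, $\sigma_2$ and $\sigma_2\sigma_1\sigma_2^{-1}$. The word may be empty.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{braidthm}]
Let $G_0$ and $\tau$ be given by Lemma \ref{couple}, and fix $1\le k\le n-2$. By Lemma \ref{dense} and Remark \ref{powers}, Proposition \ref{exist} gives a block in $\wedge^k\psi(G_0)$. For $n=3$ we take $Z_0=\psi(\sigma_1)$. For $n\ge4$ we use Lemma \ref{four}, and the block is heavy.

Lift the matrices of the block to $G_0$, and let $\nu$ be the law of the lifted random element. Apply Lemma \ref{couple}, and condition on $m$ and the $u_i$. Then $\chi_k(w_N)$ is a trace as in Theorem \ref{product}, with $A_m=\wedge^k\psi(u_mu_0)$. Doing this for each $k$, we find $c>0$ for which the following are overwhelmingly likely:
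\begin{align}
\deg\chi_1(w_N)&\ge cN+e(w_N)/(n-1),\label{b1}\\
|\lc\chi_k(w_N)|&\ge e^{cN}\quad\text{for }1\le k\le n-2,\text{ if }n\ge4.\label{b2}
\end{align}
By Hoeffding's inequality, $|e(w_N)|\le cN/3$ is also overwhelmingly likely. Together with (\ref{b1}), it gives
\begin{equation}\label{b3}
\deg\chi_1(w_N)>2|e(w_N)|.
\end{equation}

Let $n=3$. If $L_N$ is not fibred, the word in Ni's theorem has $|e(w_N)|$ letters. The Burau matrix of each letter has degree at most $2$. This contradicts (\ref{b3}), and i) follows.

Let $n\ge4$. Apply Lemma \ref{couple} again, with $\nu$ uniform on $\{1,\theta_n^\tau\}$. Since $\theta_n$ is central, $w_N=u\theta_n^{\tau J}$, where $u=u_0\cdots u_m$ and $J$ is binomial with parameters $m$ and $1/2$. Thus $\chi_k(w_N)=t^{kn\tau J}\chi_k(u)$. Given $u$, two nonzero terms of (\ref{burau}) have equal degree for at most one value of $J$. Each value has probability $O(m^{-1/2})$. So with probability $1-O(N^{-1/2})$, the nonzero terms of (\ref{burau}) have distinct degrees. By (\ref{b3}), the highest is neither $\chi_0=1$ nor $\chi_{n-1}=(-t)^{e(w_N)}$. Now (\ref{b2}) gives ii).
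\end{proof}

\section{Proof of the main theorem}

We will vary $w$ only by inserting elements of the Torelli group $\mathcal I\subset\Mod(\Sigma)$. This keeps the cohomology of $M(w)$ fixed, as a subgroup of $H^1(\Sigma)$. The role of $\psi$ is played by the Magnus representation, which we now recall; see for example \cite{Su}.

Write $\pi_1(\Sigma)=\langle x_1,y_1,\dots,x_g,y_g\mid\prod[x_i,y_i]\rangle$. We use Notation \ref{several} with $H=H_1(\Sigma)$ and $z=[x_1]$. In the cellular chain complex over $\mathcal L$, the 1-cell $e_{x_1}$ has boundary $z-1$, and $e_{y_1}$ has coefficient $z-1$ in the boundary of the 2-cell. Since $z-1$ is a unit, $H_1(\Sigma;\mathcal L)$ is free, with basis
$$e_u-\frac{[u]-1}{z-1}e_{x_1},\qquad u\in\{x_2,y_2,\dots,x_g,y_g\}.$$
For an integral class $\phi$, let $H_1(\Sigma;\phi)$ denote homology with coefficients in $\mathcal R$ twisted by $t^\phi$. If $\phi(z)\ne0$, the same formula gives a basis of it.

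A diffeomorphism representing an element of $\mathcal I$ lifts to the universal abelian cover, and its lifts commute with the deck group $H$. All these lifts together act on $H_1(\Sigma;\mathcal L)$ through a group $\Gamma\subset GL_{2g-2}(\mathcal L)$. Their action on $H_1(\Sigma;\phi)$ is obtained by specialization.

\begin{prop}\label{magnus}
The group $\Gamma$ satisfies the hypotheses of Proposition \ref{exist} for $k=g-1$, with $|\lc(\lambda_1\cdots\lambda_{g-1})|=2^{g-1}$.
\end{prop}
\begin{proof}
Let $V$ be the first homology of $\Sigma$ over the fraction field of $\mathbb Z[H]$. It carries the intersection form $\langle x,y\rangle=\sum_h(x\cdot hy)h$, which is skew-Hermitian for the involution $\bar h=h^{-1}$. A separating curve $a$ lifts to closed curves, and we also write $a$ for the class of one lift. Twisting about all the lifts gives an element $T_a=1+N_a$ of $\Gamma$, where $N_ax=\langle x,a\rangle a$. The lifts are disjoint, so $N_a^2=0$.

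Choose disjoint curves $c_1,\dots,c_{g-1}$ in the class $z$, cutting $\Sigma$ into a cyclic chain of two-holed tori $Y_1,\dots,Y_{g-1}$. The twisted homology of each $c_i$ vanishes. Hence $V$ is the orthogonal direct sum of the planes
$$V_i=H_1(Y_i)\cong H_1(Y_i,\partial Y_i).$$

In $Y_i$ take disjoint arcs $p_i,q_i$ joining the two holes, which form a nonseparating curve when each hole is collapsed to a point. Let $a_i$ and $b_i$ be the frontiers of regular neighbourhoods of $\partial Y_i\cup p_i$ and $\partial Y_i\cup q_i$ in $Y_i$. Each bounds a one-holed torus, so it separates $\Sigma$. Write $\doteq$ for equality up to a factor in $\pm H$. The curve $a_i$ runs along $p_i$, around a hole, and back along $p_i$. Thus $a_i\doteq(z-1)p_i$ in $H_1(Y_i,\partial Y_i)$.

The curve $b_i$ meets $p_i$ in two points of opposite signs. A loop joining these points along $p_i$ and returning along $b_i$ is homologically nontrivial in the collapsed torus. So its class $z_i\in H$ is not $1$, and
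$$\omega_i:=\langle a_i,b_i\rangle\doteq(z-1)(z_i-1)\ne0.$$
In particular $a_i,b_i$ is a basis of $V_i$.

The element $T_{a_i}^2T_{b_i}$ is the identity on $V_j$ for $j\ne i$. On $V_i$ it has determinant $1$ and trace
$$2-2\omega_i\bar\omega_i=2-2(2-z-z^{-1})(2-z_i-z_i^{-1}).$$
This has positive degree and topmost coefficient $-2$. So the eigenvalues on $V_i$ are $\lambda_i^{\pm1}\in\mathcal K$, with $\deg\lambda_i>0$ and $\lc\lambda_i=-2$. We take $Z_0=\prod_iT_{a_i}^2T_{b_i}$.

It remains to prove density. Let $\mathfrak g$ be the Lie algebra of the Zariski closure of $\Gamma$. It contains $N_a$ for every separating $a$. The pair $N_{a_i},N_{b_i}$ generates $\mathfrak{sl}(V_i)$. If $g\ge3$, opposite twists about the two boundary curves of $Y_i$ give an element of $\mathcal I$. One of its lifts is the deck transformation $z^{\pm1}$ over $Y_i$ and the identity over the other pieces, away from the twisting annuli. If $g=2$, we use the deck transformation $z$ itself. In both cases $\mathfrak g$ contains the projection onto $V_i$. Hence $\mathfrak g\supset\bigoplus_i\mathfrak{gl}(V_i)$.

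We may assume that the $p_i$ join up to a closed curve. Let $a$ be the boundary of a regular neighbourhood of the union of this curve with $c_1$. Then $a$ is separating, and its component in each $V_i$ is $\doteq(z-1)p_i\doteq a_i$. So $N_a$ has a nonzero component in every $\Hom(V_j,V_i)$. For $i\ne j$ these spaces are distinct weight spaces for the projections, and they are irreducible under $\mathfrak{gl}(V_i)\oplus\mathfrak{gl}(V_j)$. Therefore they all lie in $\mathfrak g$, and $\mathfrak g=\mathfrak{gl}(V)$.
\end{proof}

Let $\phi\in H^1(M(w);\mathbb Z)$ be primitive, and let $\Delta_{w,\phi}$ be its one-variable Alexander polynomial. We also write $\phi$ for its restrictions to $U$ and $\Sigma$, which are primitive too. The class $w^*\phi$ vanishes on the curves $\beta_j$, so lifts of these curves define the first map in the sequence
\begin{equation}\label{compose}
\mathcal R^{g-1}\longrightarrow H_1(\Sigma;w^*\phi)\stackrel{w_*}{\longrightarrow}H_1(\Sigma;\phi)\longrightarrow H_1(U;\phi).
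\end{equation}
The isomorphism $w_*$ is defined up to a power of $t$.

\begin{lem}\label{det}
The module $H_1(U;\phi)$ is free of rank $g-1$. The determinant of the composite (\ref{compose}) is $\Delta_{w,\phi}$ times a unit of $\mathcal R$. It is nonzero if $b_1(M(w))=1$.
\end{lem}
\begin{proof}
Take free generators of $\pi_1(U)$, on which $\phi$ has values $n_1,\dots,n_g$, with $n_g\ne0$. Since $t^{n_g}-1$ is a unit, the first $g-1$ coordinates of a cellular 1-cycle identify $H_1(U;\phi)$ with $\mathcal R^{g-1}$.

The curves $w(\beta_j)$ give $g-1$ relators for $\pi_1(M(w))$. Let $m_i$ be the minor of their Fox matrix omitting the $i$th generator. The determinant in question is $m_g$, up to a unit, and $\Delta_{w,\phi}=\gcd(m_1,\dots,m_g)$. Since the relators are cycles, $m_i(t^{n_g}-1)=\pm m_g(t^{n_i}-1)$. As $\phi$ is primitive, the $t^{n_i}-1$ have greatest common divisor $t-1$. Hence $m_g$ equals $\Delta_{w,\phi}\,(t^{n_g}-1)/(t-1)$, up to a factor $\pm t^a$.

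If $b_1(M(w))=1$, the Fox matrix has rank $g-1$ at $t=1$. So some $m_i$ is nonzero, and $\Delta_{w,\phi}\ne0$.
\end{proof}

\begin{prop}\label{oneclass}
Let $\mu$ be admissible on a subgroup of $\Mod(\Sigma)$ containing $\mathcal I$. For each $w$ choose a primitive class $\phi_w\in H^1(M(w);\mathbb Z)\subset H^1(\Sigma;\mathbb Z)$, depending only on the action of $w$ on $H$. Then for some $c>0$, it is overwhelmingly likely that $\Delta=\Delta_{w_N,\phi_{w_N}}$ satisfies $\Delta=0$ or $|\lc\Delta|\ge e^{cN}$.
\end{prop}
\begin{proof}
Take $G_0$ and $\tau$ from Lemma \ref{couple}. Let $\mathcal I^\tau$ be the subgroup generated by the $\tau$th powers of elements of $\mathcal I$. It lies in $G_0$ and is normal in $\Mod(\Sigma)$. Apply Proposition \ref{exist} to the lifts of its elements, using Proposition \ref{magnus} and Remark \ref{powers}. We obtain a nonempty open cone $\mathcal C\subset H^1(\Sigma;\mathbb R)$ and a random element $\gamma$ of $\mathcal I^\tau$, with a chosen lift, taking finitely many values. For every integral $\phi\in\mathcal C$, it acts on $\wedge^{g-1}H_1(\Sigma;\phi)$ as the random element of a heavy block.

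Every nonzero real class $\phi$ can be moved into $\mathcal C$ by a mapping class. To see this, choose a primitive integral $\eta\in\mathcal C$ with $\phi\cdot\eta\ne0$. The powers of a Dehn twist send $\phi$ to the classes $\phi+j(\phi\cdot\eta)\eta$, $j\in\mathbb Z$, and some of these lie in $\mathcal C$. By compactness of the unit sphere, there are $h_1,\dots,h_r\in\Mod(\Sigma)$ such that each $\phi\ne0$ has $h_j^*\phi\in\mathcal C$ for some $j$.

Let $\nu$ be the law of $\prod_{j=1}^rh_j\gamma_jh_j^{-1}$, where the $\gamma_j$ are independent copies of $\gamma$. It is supported in $\mathcal I^\tau$. By Lemma \ref{couple},
$$w_N=u_0g_1u_1\cdots g_mu_m,\qquad g_i=\prod_{j=1}^rh_j\gamma_{ij}h_j^{-1}.$$
Condition on $m$ and the $u_i$, with $m\ge8$. The $\gamma_{ij}$ are then independent copies of $\gamma$. They act trivially on $H$, so $\phi=\phi_{w_N}$ and $w_N^*\phi$ are already determined. For each $i$ choose $j(i)$ such that
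$$\phi_i=h_{j(i)}^*(u_0\cdots u_{i-1})^*\phi\in\mathcal C.$$
Condition further on all $\gamma_{ij}$ with $j\ne j(i)$.

Now factor the map $(w_N)_*$ in (\ref{compose}) according to this word. The remaining random factor $\gamma_{i,j(i)}$ acts on $H_1(\Sigma;\phi_i)$. The maps between consecutive random factors are fixed isomorphisms, and the maps at the two ends are fixed too. Taking $(g-1)$st exterior powers, we find that the determinant of (\ref{compose}) is
$$x\,G_1A_1\cdots A_{m-1}G_m\,y=\tr(G_1A_1\cdots G_mA_m),\qquad A_m=yx.$$
Here $x$ is a fixed row over $\mathcal R$, $y$ is a fixed column over $\mathcal R$, and $A_1,\dots,A_{m-1}$ are fixed invertible matrices over $\mathcal R$. The $G_i$ are independent random elements of heavy blocks.

If $A_m=0$, then $\Delta=0$ by Lemma \ref{det}. Otherwise that lemma and Theorem \ref{product} give $|\lc\Delta|\ge2^{m/2}$, with conditional probability at least $1-2^{-m}$. A linear lower bound on $m$ is overwhelmingly likely, so the proposition follows.
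\end{proof}

The last ingredient is a standard expander argument, as in Kowalski \cite{Ko}. We include it because $\mu$ is not assumed to be symmetric or finitely supported.

\begin{lem}\label{betti}
If $\mu$ is admissible on $\Mod(\Sigma)$, then $b_1(M(w_N))=1$ is overwhelmingly likely.
\end{lem}
\begin{proof}
Let $p\ge5$ be prime, and let $\Omega$ be the set of Lagrangians in $H_1(\Sigma;\mathbb F_p)$. Let $L_U\in\Omega$ be the kernel of the map to $H_1(U;\mathbb F_p)$, and choose $L_\beta\in\Omega$ containing the $\beta_j$. If $wL_\beta$ is transverse to $L_U$, then $H_1(M(w);\mathbb F_p)$ has dimension one, so $b_1(M(w))=1$. We have $|\Omega|=\prod_{i=1}^g(1+p^i)\le p^{2g^2}$, and exactly $p^{g(g+1)/2}$ Lagrangians are transverse to $L_U$. The proportion which are not is therefore at most $2/p$.

In Lemma \ref{couple}, let $\nu$ be uniform on a finite symmetric generating set of $G_0$ containing $1$. The image of $G_0$ in $Sp_{2g}(\mathbb Z)$ has finite index, so it has Kazhdan's property (T) \cite{BHV}. It contains the commutator subgroup, so it maps onto the perfect group $Sp_{2g}(\mathbb F_p)$, and is transitive on $\Omega$. Hence averaging over $\nu$ has norm at most $\rho$ on the functions of mean zero in $\ell^2(\Omega)$, for some $0<\rho<1$ independent of $p$. The $u_i$ act isometrically on this space.

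Given $m$ and the $u_i$, the probability that $w_NL_\beta$ is not transverse to $L_U$ is thus at most $2/p+\rho^mp^{g^2}$. Choose $p$ between $\rho^{-m/(2g^2)}$ and twice this number. The bound then decays exponentially in $m$, which proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mainthm}]
The subgroup $H^1(M(w);\mathbb Z)$ of $H^1(\Sigma;\mathbb Z)$ is cut out by $2g-1$ linear equations, which depend only on the action of $w$ on $H$. So classes $\phi_w$ as in Proposition \ref{oneclass} exist. By Lemma \ref{betti}, it is overwhelmingly likely that $b_1(M(w_N))=1$. In that case $\phi_{w_N}$ generates the first cohomology, its polynomial is $\Delta_{M(w_N)}$, and this is nonzero by Lemma \ref{det}. Proposition \ref{oneclass} now gives the theorem.
\end{proof}

\begin{rem}
Proposition \ref{oneclass} also applies to walks on $\mathcal I$ itself. If $M(1)$ is a solid torus, such a walk produces knots in integral homology spheres. These knots, too, are fibred with exponentially small probability.
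\end{rem}

\begin{rem}
If the $\beta_j$ are allowed to separate $\Sigma$, then $M(w)$ may have several boundary tori, and $b_1\ge2$. The proof of Proposition \ref{oneclass} is unchanged, and shows that any one class prescribed by the action on homology is almost never fibred. We do not prove that all classes fail to fibre at once in that case.
\end{rem}

\end{document}
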